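\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
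\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}

\title[The inverse problem for $x^2+t$]{The inverse problem for the arboreal Galois representations of $x^2+t$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega_\infty$ be the automorphism group of the infinite rooted binary tree. We determine all closed subgroups of $\Omega_\infty$ that are the image of the arboreal Galois representation of $x^2+t$ for infinitely many $t\in\Q$. Up to conjugation there are fourteen, of index $1$, $2$, $4$ or $8$. The result is unconditional. In index two it removes Vojta's conjecture from a theorem of Ferraguti, Pagano and Casazza. Over an arbitrary number field the same fourteen groups occur infinitely often, together with at most one more, which does so over suitable fields. The main step produces primitive prime divisors of odd multiplicity in every branch of the tree, by combining Hilbert reciprocity with real dynamics near the parameter of period three. Finally, we show that infinitely many distinct subgroups of index two are realized by quadratic polynomials over $\Q$.
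\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field and let $f\in K[x]$ be a quadratic polynomial whose iterates $f^{(n)}$ are all separable. The roots of the iterates form an infinite rooted binary tree. The Galois action on this tree is the arboreal representation $\rho_f\colon\gal(\overline K/K)\to\Omega_\infty$, where $\Omega_\infty$ is the automorphism group of the tree. Its image is a closed subgroup, well defined up to conjugation, and it is expected to be open apart from an explicit list of exceptions \cite[Conjecture 3.11]{jones}.

The most studied family is $f_t=x^2+t$. Building on work of Odoni \cite{odoni}, Stoll \cite{stoll92} proved surjectivity for infinitely many integers $t$, and Li \cite{li20,li21} treated further families of integers. Recently Stoll \cite{stoll26} obtained surjectivity for a set of rational parameters of positive density, all lying outside the interval $(-2,-1.54\ldots)$.

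The \emph{inverse problem}, which asks for the subgroups that arise as images, was posed by Ferraguti, Pagano and Casazza \cite{FPC}. Let us say that a closed subgroup $H\subseteq\Omega_\infty$ \emph{occurs infinitely often over $K$} if there are infinitely many $t_0\in K$ such that the image attached to $f_{t_0}$ over $K$ is conjugate to $H$. It is shown in \cite{FPC} that among the subgroups of index two only five, called $\cG_1,\dots,\cG_5$, can occur infinitely often over $\Q$. By \cite[Theorem B]{FPC} the first two do, and the other three do if Vojta's conjecture holds.

In this paper we remove both the conjecture and the restriction on the index. The iterates of $f_t$ have Galois group $\Omega_\infty$ over $\Q(t)$, so an open subgroup can be specified by its fixed field. Put $c_n\coloneqq f_t^{(n)}(0)$, and choose nodes $u,v,v',w$ of the tree with
$$u^2=-t,\qquad v^2=u-t,\qquad v'^2=-u-t,\qquad w^2=v-t.$$
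Let $\cA_n$ be the subgroup of index two whose elements induce an even permutation of the $n$-th level. We consider the following fifteen groups. The last column gives the genus of the smooth projective curve $X_H$ whose function field is the fixed field of $H$.

\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|l|c|c}
$H$ & fixed field & index & genus\\ \hline
$\cG_0=\Omega_\infty$ & $\Q(t)$ & 1 & 0\\
$\cG_1$ & $\Q(t,\sqrt{-t-1})$ & 2 & 0\\
$\cG_2=\cA_2$ & $\Q(t,\sqrt{c_2})$ & 2 & 0\\
$\cG_3$ & $\Q(t,\sqrt{-tc_3})$ & 2 & 1\\
$\cG_4$ & $\Q(t,\sqrt{c_2c_3})$ & 2 & 1\\
$\cG_5=\cA_1$ & $\Q(u)$ & 2 & 0\\
$\cG_6$ & $\Q(u,vv')$ & 4 & 0\\
$\cG_7$ & $\Q(u,v)$ & 4 & 0\\
$\cG_8$ & $\Q(t,v+v')$ & 4 & 0\\
$\cG_9,\cG_{10},\cG_{11}$ & $\Q\big(u,\sqrt{(u-a)(u^3-u-1)}\big)$, $a=-1,0,1$ & 4 & 1\\
$\cG_{12}$ & $\Q(u,v,v')$ & 8 & 0\\
$\cG_{13}$ & $\Q(u,v,w)$ & 8 & 1\\ \hline
$\cA_3$ & $\Q(t,\sqrt{c_3})$ & 2 & 1
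\end{tabular}
\end{center}

The groups $\cG_1,\dots,\cG_5$ are those of \cite{FPC}. Our first main result is the following.

\begin{theoremA}
A closed subgroup of $\Omega_\infty$ occurs infinitely often over $\Q$ if and only if it is conjugate to one of the fourteen groups $\cG_0,\dots,\cG_{13}$.
\end{theoremA}

This is a dynamical counterpart of the classification of the $\ell$-adic images that occur for infinitely many $j$-invariants of elliptic curves over $\Q$ \cite{RZB,SZ}. There is an extra difficulty here. An open subgroup of $\Omega_\infty$ has infinitely many maximal subgroups, so the theorems of Hilbert and Faltings do not suffice to realize it even once.

Theorem A follows from a more precise statement, valid over any number field. The curve $X_{\cA_3}$ is the elliptic curve
$$E\colon y^2=x^3+x^2+2x+1,$$
which has rank $0$ over $\Q$ (see the proof of \cite[Proposition 5.3]{FPC}).

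\begin{theoremB}
Let $K$ be a number field.
\begin{enumerate}
\item Let $H\in\{\cG_0,\dots,\cG_{13}\}$. For a set of points $Q\in X_H(\Q)$ of positive lower density, the image attached to $f_{t(Q)}$ over $K$ is conjugate to $H$.
\item If a closed subgroup occurs infinitely often over $K$ and is not conjugate to any $\cG_i$, then it is $\cA_3$, and $E(K)$ is infinite.
\item If $K$ contains a field $k$ with exactly one real place such that $E(k)$ is infinite, then $\cA_3$ occurs infinitely often over $K$.
\end{enumerate}
\end{theoremB}

There are cubic fields $k$ as in (3), by Remark \ref{cubic}. Over every number field containing one of them, exactly fifteen conjugacy classes therefore occur infinitely often. We do not decide whether $\cA_3$ occurs infinitely often whenever $E(K)$ is infinite, nor whether the density in (1) is $1$. We also say nothing about groups that occur for finitely many parameters only.

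Our last result shows that the list becomes infinite, already in index two, once one leaves the family $x^2+t$.

\begin{theoremC}
For every $n\geq1$ there are infinitely many monic quadratic polynomials $f\in\Q[x]$ with $\im(\rho_f)=\cA_n$.
\end{theoremC}

By \cite[Theorem C]{FPC}, no two of the $\cA_n$ are isomorphic as topological groups.

The heart of the paper is Proposition \ref{primitive}, which supplies the primitive prime divisors of odd multiplicity that \cite{FPC} obtains from Vojta's conjecture. Its proof uses three earlier ideas. One is M\"obius inversion of the critical orbit \cite{odoni}. The second is reduction modulo $c_j+c_{j+1}$, where the orbit changes sign and then becomes constant \cite{stoll92}. The third is to refute a relation modulo squares by means of quadratic characters attached to its smallest index \cite{stoll26}. We add to these a reciprocity law that uses cycles of length up to three and applies to each factor of a reducible iterate. We also give a way of choosing points on $X_H$ for which only the real place contributes to this law. Some of the curves in the table have been studied before, by Hindes \cite{hindes} in connection with the third iterate and by Faber, Hutz and Stoll \cite{FHS} in connection with rational preimages of $0$.

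The paper is organized as follows. Section \ref{generic} introduces the curves $X_H$, and Section \ref{genus} finds those of genus at most one. In Section \ref{realizing} we reduce Theorems A and B to Proposition \ref{primitive}, which is proved in Section \ref{main}. Section \ref{proofC} contains the proof of Theorem C.

\subsection*{Notation and conventions}
We write $L_n$ for the $n$-th level of the tree, $\St(n)$ for its pointwise stabilizer, and $\Omega_n=\Omega_\infty/\St(n)$. A node $y$ lies \emph{above} a node $z$ if $f^{(i)}(y)=z$ for some $i\geq 0$. From now on $f=x^2+t$. Our indexing differs from that of \cite{FPC}, and we do not adjust signs, so that $c_1=t$.

A prime of a number field is a finite place. We write $(a,b)_\fp$ for the Hilbert symbol, and $(a,b)$ for the Brauer class of a quaternion algebra. Densities in $X_H(k)$ refer to the ordering of points $Q$ by the height of $t(Q)$.

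\section{The generic tree and its curves}\label{generic}

In this section we collect the basic properties of the curves $X_H$. We begin with a standard computation of inertia, in a form that keeps track of the branch of the tree.

\begin{lemma}\label{inertia}
Let $F$ be a field with a discrete valuation $\ord$ of residue characteristic different from $2$. Let $t\in F$ be integral, with $c_i\neq 0$ for all $i\geq 1$, and let $g\in F[x]$ be a monic divisor of $f^{(N)}$. Suppose that $0$ has exact period $n>N$ in the residue field and that $\ord g(c_{n-N})$ is odd. Then the Galois group of $f^{(n)}$ over $F$ contains the transposition of the two children of some node of $L_{n-1}$ lying above a root of $g$.
\end{lemma}

\begin{proof}
Since $c_1,\dots,c_{n-1}$ are units, the reduction of $f^{(n-1)}$ is separable. Its splitting field $F'$ is therefore unramified, and we extend the valuation to $F'$. As $c_n=\prod_{y\in L_{n-1}}(t-y)$, exactly one $y_0\in L_{n-1}$ is congruent to $t$. The part of this product over the nodes above the roots of $g$ is $g(c_{n-N})$. Hence $y_0$ is such a node, and $\ord(y_0-t)$ is odd. The roots of $f^{(n)}$ are the elements $\pm\sqrt{y-t}$. Inertia exchanges $\pm\sqrt{y_0-t}$ and fixes the others.
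\end{proof}

Now let $t$ be an indeterminate. We have $c_n=\prod_{d\mid n}b_d$, where the polynomials $b_d\in\Q[t]$ are separable and pairwise coprime. Moreover
$$b_1=t,\qquad b_2=t+1,\qquad b_3=t^3+2t^2+t+1,\qquad \deg b_n\geq 6\ \text{ for } n\geq4$$
(see \cite[Propositions 5.2 and 5.3]{FPC} and their proofs). Apply Lemma \ref{inertia} with $g=x$ at a root of $b_n$. By induction on $n$, the Galois group of $f^{(n)}$ over $\overline\Q(t)$ is $\Omega_n$.

Let $\cK_n$ be the splitting field of $f^{(n)}$ over $\Q(t)$, and let $\cK_\infty=\bigcup_n\cK_n$. For an open subgroup $H$, the field $\cK_\infty^H$ is thus the function field of a smooth, projective, geometrically integral curve $X_H/\Q$.

Let $K$ be a number field, and let $t_0\in K$ be such that $0$ is not periodic for $f_{t_0}$. A place of $K\cK_\infty$ above $t_0$ is unramified. It identifies the generic tree with the tree of $f_{t_0}$, and its decomposition group with the arboreal image. So this image lies in a conjugate of $H$ if and only if $t_0\in t(X_H(K))$.

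We call the poles of $t$ on $X_H$ the \emph{cusps}.

\begin{lemma}\label{cusps}
Every cusp of $X_H$ is a rational point.
\end{lemma}

\begin{proof}
If $y\in u\Q[[1/u]]$, then its preimages $\pm u\sqrt{1+y/u^2}$ lie in $u\Q[[1/u]]$ as well. Hence $\cK_\infty$ embeds in $\Q((1/u))$. Since $\cK_\infty/\Q(t)$ is Galois, all its places above $t=\infty$ have residue field $\Q$.
\end{proof}

\section{Subgroups of \texorpdfstring{$\Omega_\infty$}{Omega} of genus at most one}\label{genus}

The goal of this section is to show that the table in the introduction is complete, and to find rational points on its curves.

We use the following facts from \cite[Section 3 and Proposition 4.2]{FPC}. The signs of the permutations induced on the levels form a basis of the continuous characters $\Omega_\infty\to\F_2$. For the tree of preimages of a point $z$, the sign on level $i$ is the quadratic character attached to $z-t$ if $i=1$, and to $c_i-z$ if $i\geq2$.

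\begin{proposition}\label{fifteen}
The fifteen groups in the table represent the conjugacy classes of open subgroups $H$ for which $X_H$ has genus at most one. If $X_H$ has genus one, then $X_{H'}$ has genus at least two for every proper open subgroup $H'$ of $H$.
\end{proposition}

\begin{proof}
Put $\sigma=v/u$. Then
\begin{equation}\label{sigma}
u=\frac1{\sigma^2-1},\qquad v'^2=u^2(2-\sigma^2),\qquad w^2=u^2(\sigma^3-\sigma+1).
\end{equation}
So $\cK_2=\Q(u,v,v')$ has genus $0$. The group $\Omega_2$ is dihedral of order $8$ and has eight conjugacy classes of subgroups. These give the eight entries of genus $0$.

Now suppose that $X_H$ has genus at most one and that $H$ does not contain $\St(2)$. Put $\widetilde H=H\St(2)$, let $H_2$ be its image in $\Omega_2$, and let $F$ be its fixed field. Choose a subgroup $M$ of index two in $\widetilde H$ containing $H$. The character with kernel $M$ has a non-trivial, $\widetilde H$-invariant restriction to $\St(2)\cong\Omega_\infty^4$. By the facts recalled above, the fixed field of $M$ is $F(\sqrt{eD})$, where $e\in F^\times$ is a square in $\cK_2$ and $D$ is a non-empty product of distinct factors of the form
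$$D_{\cO,1}=\prod_{z\in\cO}(z-t),\qquad D_{\cO,i}=\prod_{z\in\cO}(c_i-z)\quad(i\geq2).$$
Here $\cO$ denotes an orbit of $H_2$ on $L_2$. Let $i$ be the largest index that appears, and let $\xi$ be a root of $b_{i+2}$.

There are eight geometric points of $X_{\St(2)}$ above $\xi$. At each of them exactly one of the four functions $c_i-z$ vanishes, to order one, because their product is $c_{i+2}$. Each $z\in L_2$ arises from two of the eight points. At all eight, the functions $c_j-z$ with $1\leq j<i$ are units and $e$ has even order. So each factor $D_{\cO,i}$ of $D$ gives
$$\frac{2|\cO|}{|H_2|}=\frac{2}{|\mathrm{Stab}_{H_2}(z)|}\in\{1,2\}\qquad(z\in\cO)$$
branch points of $X_M\to X_{\widetilde H}$ above $\xi$. This double cover has at most four branch points. Hence $i=1$, only one orbit $\cO$ appears, and its elements have stabilizers of order two in $H_2$.

After conjugating we may assume that $v\in\cO$. Then $F\subseteq\Q(u,v)$, which leaves three cases. Modulo squares, the possibilities for $eD$ are as follows.
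\begin{itemize}
\item If $F=\Q(t)$, they are $c_3$, $-tc_3$, $c_2c_3$ and $-(t+1)c_3$.
\item If $F=\Q(u)$, they are the products of $u^3-u-1$ with $u$, $u+1$, $u-1$ and $u(u^2-1)$.
\item If $F=\Q(\sigma)$, they are $\sigma^3-\sigma+1$ and $(2-\sigma^2)(\sigma^3-\sigma+1)$.
\end{itemize}
In each case the last possibility gives a curve of genus two. The other seven are the entries of genus one in the table. No two of them are conjugate. Indeed, those of index two are distinct normal subgroups, and the branch loci of those of index four are distinct even up to $u\mapsto -u$.

Each of these seven curves is a double cover of $\PP^1$ branched at a rational point and at the roots of an irreducible cubic. It is thus an elliptic curve without rational points of order two. Suppose that a subgroup $M'$ of index two in $M$ had genus one. By Lemma \ref{cusps}, the map $X_{M'}\to X_M$ would be a $2$-isogeny over $\Q$ for suitable origins. The kernel of its dual would give a rational point of order two on $X_M$. (This argument appears for $\cG_4$ in \cite[Section 5.2]{FPC}.) So all proper open subgroups of $M$ have genus at least two, and $H=M$.
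\end{proof}

\begin{lemma}\label{ranks}
For each of the fifteen groups, $X_H(\R)$ is connected. The set $X_H(\Q)$ is infinite if $H\neq\cA_3$, and $X_{\cA_3}\cong E$.
\end{lemma}

\begin{proof}
In genus $0$ we have $X_H\cong\PP^1$ by Lemma \ref{cusps}. In genus one we have the following models, in which every cubic has exactly one real root.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|c|l|c}
$H$ & $x$ & $y^2$ & $P$\\ \hline
$\cG_3$ & $-t-1$ & $x^3+x^2-1$ & $(1,1)$\\
$\cG_4$ & $1/(t+1)$ & $x^3-x+1$ & $(0,1)$\\
$\cG_9$ & $-1/(u+1)$ & $x^3+2x^2+3x+1$ & $(0,1)$\\
$\cG_{10}$ & $-1/u$ & $x^3-x^2+1$ & $(1,1)$\\
$\cG_{11}$ & $-1/(u-1)$ & $x^3+2x^2-3x+1$ & $(0,1)$\\
$\cG_{13}$ & $\sigma$ & $x^3-x+1$ & $(0,1)$\\
$\cA_3$ & $1/t$ & $x^3+x^2+2x+1$ &
\end{tabular}
\end{center}
The slope of the tangent at $P$ is always half an odd integer. So $2P$ is not integral, and $P$ has infinite order by the Nagell--Lutz theorem.
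\end{proof}

\section{Realizing the fifteen groups}\label{realizing}

In this section we reduce Theorems A and B to a statement on primitive prime divisors. Most of our groups are intransitive on the levels, so we shall need one prime for each orbit.

To each of the fifteen groups we attach a set $\cS_H$ of monic polynomials over $\Q(X_H)$. Each $g\in\cS_H$ divides an iterate $f^{(N)}$ with $N=N(g)\leq3$.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|l}
$H$ & $\cS_H$\\ \hline
$\cG_0,\dots,\cG_4,\cA_3$ & $x$\\
$\cG_5,\cG_6,\cG_9,\cG_{10},\cG_{11}$ & $x\pm u$\\
$\cG_7$ & $x+u,\ x\pm v$\\
$\cG_8$ & $(x-v)(x-v'),\ (x+v)(x+v')$\\
$\cG_{12}$ & $x\pm v,\ x\pm v'$\\
$\cG_{13}$ & $x+u,\ x+v,\ x\pm w$
\end{tabular}
\end{center}

\begin{lemma}\label{orbits}
For $n\geq3$, the orbits of $H$ on $L_n$ are the sets of nodes above the roots of $g$, for $g\in\cS_H$.
\end{lemma}

\begin{proof}
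If $H\supseteq\St(2)$, this is read off from the action on $L_2$. It is clear for $\cG_{13}$, which is the stabilizer of $w$. By \cite[Lemma 4.11]{FPC}, a subgroup of index at most two of $\Omega_\infty$ that is transitive on $L_1$ is transitive on every level. This applies to $\cG_3$, $\cG_4$ and $\cA_3$. It also applies to both projections of the subgroups $\cG_9,\cG_{10},\cG_{11}$ of $\cG_5\cong\Omega_\infty^2$, since these have the same image in $\Omega_2$ as $\cG_5$.
\end{proof}

Until the end of Section \ref{main}, $H$ is one of the fifteen groups and $X=X_H$. We put $k=\Q$ if $H\neq\cA_3$. If $H=\cA_3$, we let $k$ be a number field with exactly one real place such that $E(k)$ is infinite. In all cases $X(k)$ is infinite, and we regard $k$ as a subfield of $\R$. Once a point $Q\in X(k)$ is fixed, we write $t,c_i,g$ also for their values at $Q$.

\begin{proposition}\label{primitive}
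Let $S_0$ be a finite set of primes of $k$ containing those above $2$. There is a set $\cQ\subseteq X(k)$ of positive lower density such that every $Q\in\cQ$ has the following properties. The orbit of $0$ under $f$ is infinite. For all $g\in\cS_H$ and $n\geq7$ there is a prime $\fp\notin S_0$ such that $t$ is $\fp$-integral, $0$ has exact period $n$ modulo $\fp$, and $\ord_\fp g(c_{n-N(g)})$ is odd.
\end{proposition}

\subsection{Proposition \ref{primitive} implies Theorems A and B}

\begin{proof}
We first prove (1) and (3) of Theorem B. Let $K\supseteq k$, and include in $S_0$ the primes that ramify in $K$. For $Q\in\cQ$, a place above $Q$ identifies the image attached to $f_{t(Q)}$ over $K$ with a subgroup $G\subseteq H$. Write $G_n\subseteq H_n$ for the images in $\Omega_n$.

If $G_6\neq H_6$, then $Q$ lifts to $X_{H'}(K)$ for one of the finitely many maximal subgroups $H'$ of $H$ containing $\St(6)$. If $X$ has genus one, this happens for finitely many $Q$, by Proposition \ref{fifteen} and Faltings' theorem \cite{faltings}. If $X$ has genus $0$, such points form a thin subset of $\PP^1(\Q)$, which has density zero \cite[Sections 3.2 and 3.4]{serre}. We discard these points, so that $G_6=H_6$.

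Let $n\geq7$ and suppose that $G_{n-1}=H_{n-1}$. The primes given by Proposition \ref{primitive} are unramified in $K$, so Lemma \ref{inertia} applies over $K$. By Lemma \ref{orbits}, every $G$-orbit on $L_{n-1}$ contains a node such that the transposition of its children lies in $G_n$. The conjugates of these transpositions generate the kernel of $\Omega_n\to\Omega_{n-1}$, so $G_n=H_n$. By induction, $G=H$.

For (2), let $G$ be a closed subgroup that occurs infinitely often over $K$. Then $X_{G'}(K)$ is infinite for every open subgroup $G'\supseteq G$. By Faltings' theorem and Proposition \ref{fifteen}, every such $G'$ is conjugate to a group in the table, and so has index at most $8$. Since $G$ is the intersection of these subgroups, it is open, and is itself conjugate to a group in the table. If $G=\cA_3$, then $E(K)$ is infinite.

Theorem A follows from (1) and (2), because $E(\Q)$ is finite.
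\end{proof}

\begin{remark}\label{cubic}
For $y\in\Z$, the polynomial $x^3+x^2+2x+1-y^2$ has exactly one real root $\theta$. As $E(\Q)$ is finite, it is irreducible for all but finitely many $y$. By Northcott's theorem, only finitely many of the points $(\theta,y)$ are torsion. So for large $y$ the cubic field $k=\Q(\theta)$ satisfies the hypothesis of Theorem B(3).
\end{remark}

\section{Proof of Proposition \ref{primitive}}\label{main}

\textbf{Overview of the proof:} Fix $g\in\cS_H$. We want to show that a product $\prod_{i\in J}g(c_i)$ cannot have even valuation at all primes outside a small set $\Sigma$. Let $\gamma$ be a periodic point and let $j\leq\min J$. Modulo $c_j+\gamma$, the critical orbit passes through $-\gamma$ and then follows the cycle of $\gamma$, so the residue of the product is known. Hilbert reciprocity turns this into a relation between contributions from the poles of $t$, from $\Sigma$, and from the real place. The first vanish because $c_j+\gamma$ is a local square there. The second involve only finitely many Brauer classes, and we make them vanish by our choice of $Q$. What remains is a system of sign conditions. It has no solution when $t$ lies just to the left of the real root of $b_3$.

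\subsection{Congruences along the critical orbit}\label{congruences}

In this subsection $t\in k$ satisfies
\begin{equation}\label{twoadic}
\ord_\fp t<-\ord_\fp4\qquad\text{for all }\fp\mid2.
\end{equation}
We call a prime $\fp$ \emph{polar} if $\ord_\fp t<0$, and \emph{integral} otherwise. Integral primes are odd. The orbit of $0$ is unbounded at a polar prime, and so it is infinite. For integral $\fp$, let $\pi(\fp)$ be the exact period of $0$ modulo $\fp$, or $\infty$ if $0$ is not periodic modulo $\fp$.

\begin{lemma}\label{local}
Let $g\in k[x]$ be a non-constant monic divisor of $f^{(N)}$, let $\gamma$ be a periodic point of $f$, and let $\fP$ be a prime of $k(\gamma)$ above $\fp$.
\begin{enumerate}
\item Let $\fp$ be polar. Then $\ord_\fp g(c_i)<0$ for $i\geq1$. For $i\geq2$, the element $g(c_i)$ is a square in $k_\fp$, and $c_i+\gamma$ is a square in $k(\gamma)_\fP$.
\item Let $\fp$ be integral with $\pi=\pi(\fp)<\infty$. Then for $i\geq1$
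$$\frac{g(c_{i+\pi})}{g(c_i)}\equiv1\bmod\fp,\qquad\frac{c_{i+\pi}+\gamma}{c_i+\gamma}\equiv1\bmod\fP.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $|y|>|t|^{1/2}$, then the absolute values along the orbit of $y$ increase strictly. So $\gamma$ and the roots of $g$ have absolute value at most $|t|^{1/2}$, while $|c_i|\geq|t|$ for $i\geq1$. This gives the first claim. For $|y|\leq|t|^{1/2}$ and $i\geq2$ we have $c_i-y=c_{i-1}^2(1+\epsilon)$ with $|\epsilon|\leq|t|^{-1}<|4|$. The other claims follow from Hensel's lemma.

(2) Let $e=\ord_\fp c_\pi>0$. From $c_{1+\pi}-c_1=c_\pi^2$ we get
\begin{equation}\label{rigid}
c_{i+\pi}\equiv c_i\bmod c_\pi^2\qquad(i\geq1).
\end{equation}
In particular $\ord_\fp c_i\leq e$ for all $i\geq1$. By \eqref{rigid}, it suffices to show that $g(c_i)$ and $c_i+\gamma$ also have valuation at most $e$. The first divides $c_{i+N}$. For the second, let $l$ be a common multiple of $\pi$ and the period of $\gamma$. Modulo $c_i+\gamma$ we have $c_{i+l}\equiv\gamma\equiv-c_i$. So $c_i+\gamma$ divides $c_i+c_{i+l}$, which by \eqref{rigid} has the same valuation as $2c_i$.
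\end{proof}

\subsection{Choosing rational points}

The next lemma will dispose of the primes of small period. It uses the classical evaluation of a Brauer class through its residues, as in \cite{harari}.

\begin{lemma}\label{points}
Let $O\in X(k)$, let $\Lambda\subset X(\R)$ be an open arc with two distinct endpoints, one of which is $O$, and let $W\subseteq\Lambda$ be a non-empty open arc. Suppose given finitely many pairs $(h,\cB)$, where $h\in k(X)$ has a pole at $O$ and no zero on $\Lambda$, and $\cB\in\Br(k(X))[2]$. Fix a neighbourhood of $O$ in $X(k_\fp)$ for each $\fp\in S_0$.

Then there is a set of points $Q\in X(k)$ of positive lower density that lie in $W$ and in these neighbourhoods, and satisfy
\begin{equation}\label{vanish}
\sum_{\fp\,:\,\ord_\fp h(Q)>0}\inv_\fp\cB(Q)=0
\end{equation}
for each of the given pairs.
\end{lemma}

\begin{proof}
We may ignore finitely many points. By Merkurjev's theorem \cite{merkurjev}, each $\cB$ is a sum of classes $(a,b)$ with $a,b\in k(X)^\times$. Let $D$ be a closed point at which $h$ vanishes, with residue field $k_D$. Let $\eta_D\in k_D^\times$ be the product, over these classes, of the tame symbols
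$$(-1)^{\ord_D(a)\ord_D(b)}\big(a^{\ord_D(b)}b^{-\ord_D(a)}\big)(D).$$

Choose a finite set of primes $S\supseteq S_0$ outside which $X$ has a smooth projective model. Enlarge it so that the functions $h,a,b$ have no vertical zeros or poles, the closures of their zeros and poles are \'etale and pairwise disjoint, and the $\eta_D$ are units. We only use points $Q$ that are close to $O$ at all primes of $S$, so these primes do not appear in \eqref{vanish}.

Regard $D$ as a $k_D$-point of $X$. For a prime $\fP$ of $k_D$ outside $S$, let $m_\fP$ be the intersection multiplicity of $Q$ and $D$ at $\fP$. The primes $\fp$ in \eqref{vanish} correspond bijectively to the pairs $(D,\fP)$ with $m_\fP>0$, and such a $\fP$ has degree one over $\fp$. Write $a$ and $b$ as units times powers of a local equation for the closure of $D$. This shows that $\inv_\fp\cB(Q)$, written multiplicatively, is the power $(\eta_D/\fP)^{m_\fP}$ of a quadratic residue symbol.

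It is therefore enough to find, for each $D$, an element $\lambda\in k_D^\times$ with the following two properties:
\begin{itemize}
\item $\lambda$ is a square at the real places and at the primes above $S$;
\item $\ord_\fP\lambda\equiv m_\fP\bmod2$ for all $\fP$ outside $S$.
\end{itemize}
Indeed, Hilbert reciprocity for $(\eta_D,\lambda)$ then gives $\prod_\fP(\eta_D/\fP)^{m_\fP}=1$.

\emph{Genus $0$.} Here $k=\Q$. Before choosing $S$, fix a coordinate in which $O=\infty$ and $\Lambda=(r,\infty)$. Let $M$ be a large power of the product of the primes in $S$. Take $Q=q_1/q_2\in W$, where $q_1,q_2$ are coprime integers with
$$q_2>0,\qquad q_1\equiv1\bmod M,\qquad q_2\equiv0\bmod M.$$
These points have positive density. If $\xi$ is the coordinate of $D$, then $\lambda=q_1-q_2\xi$ has both properties, since all real conjugates of $\xi$ are at most $r$.

\emph{Genus $1$.} Take $O$ as the origin, and identify $X(\R)$ with $\R/\Z$ so that $\Lambda=(0,\ell)$ with $\ell<1$. The divisor $[2]^*(D)-2(D)-2(O)$ has degree zero and sum zero. So it is the divisor of a function $F_D\in k_D(X)$. Scale $F_D$ so that $\tau^2F_D$ takes the value $1$ at $O$, where $\tau\in k(X)$ is a uniformizer at $O$. Enlarge $S$ so that $F_D$ has no vertical zeros or poles outside $S$.

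Let $\Gamma\subseteq X(k)$ be a subgroup of finite index whose points are sufficiently close to $O$ at the primes of $S$. Take $R\in\Gamma\cap(0,\ell/2)$ with $Q\coloneqq2R\in W$, and put $\lambda=F_D(R)$. The second property follows from the shape of the divisor. By our scaling, $\lambda$ is a square above $S$. At a real place of $k_D$, the function $F_D$ is positive near $O$, and changes sign only at points whose double is the corresponding real conjugate of $D$. There are none in $(0,\ell/2)$, because $h$ has no zero on $\Lambda$. So $\lambda$ is positive there.

Finally, $\Gamma$ is infinite, and hence dense in $\R/\Z$. By compactness, finitely many translates of our set of points $R$ cover $\Gamma$. So finitely many translates of our set of points $Q$ cover the finitely generated group $X(k)$, and this set has positive lower density.
\end{proof}

\subsection{Real dynamics near the parameter of period three}

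Let $t_*=-1.7548\ldots$ be the real root of $b_3$. For real $t\leq t_*$, consider the positive numbers
$$U=\sqrt{-t},\qquad V=\sqrt{U^2+U},\qquad V'=\sqrt{U^2-U},\qquad Z=\sqrt{U^2-V'}.$$
Then $f^{(2)}(x)=(x^2-V^2)(x^2-V'^2)$. For $t<t_*$ we have $c_3=f(c_2)=f^{(2)}(c_1)>0$, and hence
\begin{equation}\label{arc}
c_1<-V,\qquad c_2>U,\qquad c_3>0.
\end{equation}

The first inequality shows that $f^{(3)}$ has eight distinct real roots. So the part of $X_{\St(3)}(\R)$ above $(-\infty,t_*)$ consists of one arc for each labelling of the first three levels. Choose an arc on which
$$(u,v,v')=(U,V,V')\ \text{ if }H\neq\cG_{13},\qquad(u,v,w)=(-U,-V',Z)\ \text{ if }H=\cG_{13}.$$
Since $H\supseteq\St(3)$, it maps to an arc $\Lambda\subset X(\R)$. One endpoint $O$ of $\Lambda$ is a cusp, which is rational by Lemma \ref{cusps}.

Along $\Lambda$, every $g\in\cS_H$ is of one of six types. We attach to it an integer $i_g$ as follows.
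\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|l|c}
type & $g$ & $i_g$\\ \hline
I & $x-U,\ x-V',\ x-Z$ & 3\\
II & $x+U,\ x+V',\ x+Z,\ (x+V)(x+V')$ & 4\\
III & $x$ & 4\\
IV & $(x-V)(x-V')$ & 2\\
V & $x-V$ & 2\\
VI & $x+V$ & 4
\end{tabular}
\end{center}
By \eqref{arc}, the function
$$h_g\coloneqq c_2c_3\prod_{1\leq i<i_g}g(c_i)$$
has no zero on $\Lambda$. It has a pole at $O$.

Let $\Phi_1=f(x)-x$, and let $\Phi_r=(f^{(r)}(x)-x)/\Phi_1$ for $r=2,3$. Write $\alpha<\beta$ for the roots of $\Phi_1$, and $\gamma_-<\gamma_+$ for those of $\Phi_2=x^2+x+t+1$. For $t$ close to $t_*$ we have, with errors less than $0.01$,
\begin{equation}\label{values}
\begin{aligned}
V&\approx1.75,& U&\approx1.32,& Z&\approx1.05,& V'&\approx0.66,\\
\alpha&\approx-0.92,& \beta&\approx1.92,& \gamma_-&\approx-1.50,& \gamma_+&\approx0.50.
\end{aligned}
\end{equation}

\begin{lemma}\label{window}
For $t<t_*$ sufficiently close to $t_*$, the following hold.
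\begin{enumerate}
\item For all $j\geq1$, the number $c_j$ is within $0.01$ of $-1.75$, $1.32$ or $0$, according as $j\equiv1$, $2$ or $0\bmod3$. In the first case $c_j<-V$.
\item There is a real $3$-cycle $\delta_0\mapsto\delta_1\mapsto\delta_2$ with $\delta_0,\delta_2>0$ and $\delta_1<-V$. Every real root $\delta\neq\delta_1$ of $\Phi_3$ satisfies $|\delta|<V$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $t\to t_*$ from the left, $c_3\to0^+$, and $f^{(3)}(x)=c_3+O(x^2)$ uniformly in $t$. So $f^{(3)}$ maps $I=[c_3/2,2c_3]$ into itself. Thus $I$ contains all $c_{3i}$ with $i\geq1$, as well as a fixed point $\delta_0$ of $f^{(3)}$. For $x\in I\cup\{0\}$, the point $f(x)$ is close to $t_*$ and $f^{(2)}(f(x))>0$, which forces $f(x)<-V$. This proves everything except the last assertion.

At a fixed point of multiplier $\mu$, the polynomial $\Phi_3$ takes the value $1+\mu+\mu^2$. So its real roots have exact period three. All points of a real $3$-cycle are at least $t=c_1$. The largest is the image of a negative point, because $f$ is increasing on $[0,\infty)$, and hence is at most $c_2$. At $t=t_*$ we have $[c_1,c_2]=[-V,U]$, and $-V$ is a simple root of $\Phi_3$, since its cycle has multiplier $0$. The assertion follows by continuity of roots.
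\end{proof}

Let $W\subset\Lambda$ be an open arc on which \eqref{values} and the conclusions of Lemma \ref{window} hold.

\subsection{A reciprocity law}

For $r\in\{1,2,3\}$, let $\Cor_r$ denote corestriction from the \'etale algebra $k(X)[\gamma]/(\Phi_r(\gamma))$ to $k(X)$. We apply Lemma \ref{points} to all pairs $(h_g,\cB)$, where $g\in\cS_H$ and $\cB$ is one of the classes
\begin{equation}\label{classes}
\big(-1,\,g(c_i)\big),\qquad\Cor_r\Big(g(c_i)\,g\big(\pm f^{(l)}(\gamma)\big),\ c_j+\gamma\Big),
\end{equation}
with $1\leq i,j\leq60$ and $0\leq l<r\leq3$. The entries are invertible, because $0$ is not preperiodic. We choose the neighbourhoods of $O$ so that the primes of $S_0$ are polar and \eqref{twoadic} holds.

Let $\cQ$ be the resulting set. We remove from it finitely many points, so that the $\Phi_r$ remain separable and the classes \eqref{classes} can be evaluated by specializing their entries. We shall show that $\cQ$ satisfies Proposition \ref{primitive}.

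Fix $Q\in\cQ$ and $g\in\cS_H$, and put $N=N(g)$. Let $\Sigma$ be the set of primes with $\ord_\fp h_g>0$. By Lemma \ref{local}(1), it consists of the integral primes that divide $c_2c_3$ or some $g(c_i)$ with $1\leq i<i_g$. So it contains every integral prime with $\pi(\fp)\leq3$. Since $g(c_i)$ divides $c_{i+N}$, every $\fp\in\Sigma$ has $\pi(\fp)\leq6$, and hence $\pi(\fp)\mid60$.

The local invariant of a corestriction is the sum of the invariants at the primes above. Lemma \ref{local}(2) therefore extends \eqref{vanish} to \emph{all} $i,j\geq1$:
\begin{equation}\label{small}
\prod_{\fp\in\Sigma}\big(-1,g(c_i)\big)_\fp=1,\qquad
\prod_{\fp\in\Sigma}\ \prod_{\fP\mid\fp}\Big(g(c_i)\,g\big(\pm f^{(l)}(\gamma)\big),\ c_j+\gamma\Big)_\fP=1.
\end{equation}
Here $\fP$ runs over the primes of the number fields that are the factors of $k[\gamma]/(\Phi_r(\gamma))$.

For a finite set of integers $J$, an integer $j\leq\min J$ and a real periodic point $\gamma$, define
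$$\varepsilon_j(\gamma)\coloneqq\sgn\prod_{i\in J}g\big(f^{(i-j)}(-\gamma)\big).$$
Note that $f^{(i-j)}(-\gamma)$ equals $-\gamma$ if $i=j$, and $f^{(i-j)}(\gamma)$ if $i>j$.

\begin{proposition}\label{reciprocity}
Let $J\subset\Z_{\geq2}$ be finite and non-empty. Suppose that $A=\prod_{i\in J}g(c_i)$ has even valuation at every integral prime outside $\Sigma$. Then $A>0$, and for $r\in\{1,2,3\}$ and $2\leq j\leq\min J$ we have
\begin{equation}\tag{$R_{r,j}$}
\prod_{\substack{\gamma\in\R,\ \Phi_r(\gamma)=0\\ \gamma<-c_j}}\varepsilon_j(\gamma)=1.
\end{equation}
\end{proposition}

\begin{proof}
The symbol $(-1,A)_\fp$ is trivial at polar primes by Lemma \ref{local}(1), and at integral primes outside $\Sigma$ by hypothesis. Its product over $\Sigma$ is $1$ by \eqref{small}. So it is trivial at the only real place, that is, $A>0$.

Now work in $k[\gamma]/(\Phi_r(\gamma))$. Put $B=\prod_{i\in J}g(f^{(i-j)}(-\gamma))$, and consider the symbols $(AB,c_j+\gamma)_\fP$. They are trivial above polar primes by Lemma \ref{local}(1), and their product above $\Sigma$ is $1$ by \eqref{small}.

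Let $\fP$ lie above an integral prime $\fp\notin\Sigma$. Since $\pi(\fp)>3$, no point of the cycle of $\gamma$ is congruent to $0$ modulo $\fP$. As $g$ divides $f^{(N)}$, it follows that $B$ is a unit at $\fP$. If $c_j+\gamma$ is a unit, the symbol is trivial because $AB$ has even valuation. If not, then $c_j\equiv-\gamma$, so $A\equiv B\not\equiv0\bmod\fP$. Then $AB$ is a local square, and the symbol is again trivial.

By Hilbert reciprocity, the product of the symbols at the real places is $1$. These places correspond to the real roots $\gamma$ of $\Phi_r$. Since $A>0$, the symbol at $\gamma$ is $\varepsilon_j(\gamma)$ if $\gamma<-c_j$, and is $1$ otherwise.
\end{proof}

We now show that these sign conditions are inconsistent.

\begin{proposition}\label{independent}
Let $J\subset\Z_{\geq i_g}$ be finite and non-empty. Then $A=\prod_{i\in J}g(c_i)$ has odd valuation at some integral prime outside $\Sigma$.
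\end{proposition}

\begin{proof}
Suppose not, so that Proposition \ref{reciprocity} applies. Put $m=\min J\geq i_g$. By \eqref{values} and Lemma \ref{window}, the roots that appear in $(R_{r,j})$ are governed by the following rules.
\begin{itemize}
\item For $r=1$: $\alpha$ appears if and only if $j\not\equiv2\bmod3$, and $\beta$ never does.
\item For $r=2$: $\gamma_-$ always appears, and $\gamma_+$ does if and only if $j\equiv1\bmod3$.
\item For $r=3$: $\delta_1$ always appears, and $\delta_0,\delta_2$ do not when $j\in\{2,3\}$.
\end{itemize}

\emph{Type I.} Here $g$ is negative at $\gamma_-,\gamma_+,-\gamma_+$ and positive at $-\gamma_-$. Since $m>2$, relation $(R_{2,2})$ says that $|J|$ is even. Then $\varepsilon_m(\gamma_-)=-1$ and $\varepsilon_m(\gamma_+)=1$, which contradicts $(R_{2,m})$.

\emph{Types II and III.} Here $g$ is negative at $\gamma_-$ and positive at $\gamma_+$ and $-\gamma_-$. Since $m>3$, relations $(R_{2,2})$ and $(R_{2,3})$ say that $J$ has an even number of even elements and an even number of odd elements. Hence
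$$\varepsilon_m(\gamma_-)=(-1)^{\#\{i\in J\,:\,i>m,\ i\equiv m\bmod2\}}=-1.$$
In type II we also have $g(-\gamma_+)>0$, so $\varepsilon_m(\gamma_+)=1$, which contradicts $(R_{2,m})$. In type III, relation $(R_{2,m})$ fails if $m\not\equiv1\bmod3$. If $m\equiv1\bmod3$, then $(R_{1,m})$ fails, because $\varepsilon_m(\alpha)=(-1)^{|J|-1}=-1$.

\emph{Type IV.} Here $g$ is positive at $\gamma_-,\gamma_+,-\gamma_+$ and negative at $-\gamma_-$. So $\varepsilon_m(\gamma_-)=-1$ and $\varepsilon_m(\gamma_+)=1$, which contradicts $(R_{2,m})$.

\emph{Type V.} Every $g(c_i)$ is negative and $A>0$, so $|J|$ is even. Among the numbers $\pm\delta$, with $\delta$ a real root of $\Phi_3$, the polynomial $g$ is positive only at $-\delta_1$. So $\varepsilon_m(\delta_1)=-1$, and $\varepsilon_m(\delta)=1$ for $\delta\neq\delta_1$. This contradicts $(R_{3,m})$.

\emph{Type VI.} Let $n_a$ be the number of $i\in J$ with $i\equiv a\bmod3$. We have $g(c_i)<0$ exactly when $i\equiv1\bmod3$, so $A>0$ shows that $n_1$ is even. Among the numbers $\pm\delta$, the polynomial $g$ is negative only at $\delta_1$. Hence $\varepsilon_j(\delta)=1$ for $\delta\notin\{\delta_0,\delta_1,\delta_2\}$, while
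$$\varepsilon_j(\delta_0)=(-1)^{n_{j+1}},\qquad\varepsilon_j(\delta_2)=(-1)^{n_{j+2}},\qquad
\varepsilon_j(\delta_1)=\begin{cases}(-1)^{n_j}&\text{if }j<m,\\(-1)^{n_j-1}&\text{if }j=m.\end{cases}$$
Since $m>3$, relations $(R_{3,2})$ and $(R_{3,3})$ say that $n_2$ and $n_0$ are even. Then $(R_{3,m})$ fails.
\end{proof}

\subsection{End of proof of Proposition \ref{primitive}}

\begin{proof}
The orbit of $0$ is infinite by \eqref{twoadic}. Let $n\geq7$, and put
$$J=\{d-N\ :\ d\mid n,\ n/d\text{ squarefree},\ d\geq N+i_g\}.$$
This set contains $n-N$, since $N+i_g\leq7$. By Proposition \ref{independent}, there is an integral prime $\fp\notin\Sigma$ at which $A=\prod_{i\in J}g(c_i)$ has odd valuation. It is not in $S_0$, as those primes are polar.

If $\fp$ divides $g(c_{d-N})$, then it divides $c_d$, so $\pi=\pi(\fp)$ divides $d$. This happens for some $d\mid n$, and so $\pi\mid n$. By Lemma \ref{local}(2), the valuation $\ord_\fp g(c_{d-N})$ has the same value $e>0$ for all multiples $d>N$ of $\pi$.

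Because $\fp\notin\Sigma$, we have $\pi\geq4>N$, and so $\fp$ divides $g(c_{\pi-N})$. Using $\fp\notin\Sigma$ once more, we get $\pi\geq N+i_g$. The inequality in the definition of $J$ thus excludes no multiple of $\pi$, and
$$\ord_\fp A=e\cdot\#\{d\ :\ \pi\mid d\mid n,\ n/d\text{ squarefree}\}=e\cdot2^{\omega(n/\pi)},$$
where $\omega$ counts distinct prime factors. This number is odd, so $\pi=n$ and $e$ is odd.
\end{proof}

This completes the proofs of Theorems A and B.

\section{Proof of Theorem C}\label{proofC}

The cases $n=1,2$ are contained in Theorem A, so let $n\geq3$. We use the same reciprocity argument with a rational fixed point. The base point of the tree is chosen so that the relation defining $\cA_n$ holds identically.

For $a\in\Q$, put $b=1-a$ and $t=ab$, so that $a$ and $b$ are the fixed points of $f=x^2+t$. Put
$$y=c_{n-1},\qquad z=a-2a(y+a),\qquad d_1=z-t,\qquad d_i=c_i-z\quad(i\geq2).$$
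A direct computation gives
\begin{equation}\label{identities}
d_n=(y+a)^2,\qquad a-z=2a(y+a),\qquad -a-z=2a(y-b).
\end{equation}

We apply \cite[Theorem A(1b)]{FPC} to the monic quadratic polynomial $\widetilde f(x)=f(x+z)-z$. In our notation it says the following. If all $d_i$ are non-zero and $d_n=d^2$ with $d\in\Q$, then $\im(\rho_{\widetilde f})=\cA_n$ if and only if the numbers $2(y+d)$ and $d_i$, $i\neq n$, are independent in $\Q^\times/\Q^{\times2}$. We take $d=-(y+a)$, so that $2(y+d)=-2a$.

Let $T$ be the finite set consisting of $3$ and of the primes that divide the numerator of one of the positive numbers $f_{1/4}^{(m)}(0)+\frac12$, for $2\leq m\leq n-2$. These numerators are odd. Modulo $5$ we have $\frac14\equiv-1$, so each of these numbers is congruent to $2$ or $3$. In particular $2,5\notin T$.

By weak approximation there are infinitely many $\lambda\in\Q$ with
$$\lambda>1,\qquad\lambda\in3+8\Z_2,\qquad\lambda\in\Z_5,\qquad\ord_p\lambda<0\ \text{ for all }p\in T.$$
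Theorem C therefore follows from the next proposition.

\begin{proposition}
For such $\lambda$ and $a=(5\lambda^2+1)/2$, we have $\im(\rho_{\widetilde f})=\cA_n$.
\end{proposition}

\begin{proof}
In $\Z_2$ we have, modulo $8$,
$$a\equiv-1,\qquad t\equiv-2,\qquad c_i\equiv2\quad(i\geq2),\qquad z\equiv1.$$
So the $d_i$ with $i\geq2$ are non-zero $2$-adic squares, while $d_1$ and $-2a$ have the independent classes $3$ and $2$. Any relation modulo squares thus involves only the $d_i$ with $i\geq2$.

Suppose that there is a non-trivial relation not involving $d_n$. Adding the index $n$ if necessary, we obtain a non-empty set $J\subset\Z_{\geq2}$ of even size such that $\prod_{i\in J}d_i$ is a square. Put $m=\min J$ and $M=c_m+a$. We record what happens at each place.

\begin{enumerate}
\item[(a)] Since $a>2$, we have $t<-2$ and $M>0$.
\item[(b)] Both $M$ and $y+a$ are squares in $\Q_2$.
\item[(c)] If $\ord_pa<0$, then $p$ is odd and $\ord_pa$ is even. The numbers $M$, $y$ and $y+a$ are squares in $\Q_p$, by the computation in Lemma \ref{local}(1).
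\item[(d)] If $\ord_pa>0$, then $p\neq2,5$ and $-5$ is a square in $\Q_p$. We have $c_i\equiv a\bmod a^2$ for $i\geq1$. So $M/2a$ is a square in $\Q_p$, and $y-b\equiv-1\bmod p$.
\item[(e)] Let $p$ be odd, with $\ord_pa=0$ and $\ord_pM>0$. Then $c_m\equiv-a$ and $c_i\equiv a\bmod p$ for $i>m$. By \eqref{identities},
$$\prod_{i\in J}d_i\equiv(2a)^{|J|}(y-b)(y+a)^{|J|-1}\bmod p.$$
So if $(y+a)(y-b)$ is a unit at $p$, then it is a square in $\Q_p$.
\end{enumerate}

\emph{Case $1$: $m\leq n-2$.} Consider the symbols $(10a,M)_p$. They are trivial at the places in (a), (b) and (c). In (d) we get $(10a,2a)_p=(-5,2a)_p=1$. At $p=5$ we have $a\equiv\frac12$ and $t\equiv\frac14$, so $M$ is congruent to $2$ or $3$, and the symbol is $-1$.

At any other prime $10a$ is a unit, so the symbol is trivial unless we are in (e). In that case $2a-1$ is a unit, since otherwise $p\in T$. As $y\equiv a$, we find that
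$$(y+a)(y-b)\equiv2a(2a-1)=10a\lambda^2\bmod p$$
is a unit. So $10a$ is a square in $\Q_p$, and the symbol is trivial again. This contradicts Hilbert reciprocity.

\emph{Case $2$: $m=n-1$.} In $\Q_3$ we have $|y|\geq|t|=|a|^2>1$, so that $|y|<|z|=|ay|<|y|^2$. Hence $d_i=c_{i-1}^2+t-z$ is a square for $i\geq n$. On the other hand $d_{n-1}$ has the class of $2ay$. This is the class of $5$, which is not a square in $\Q_3$. So the product over $J$ is not a square.

\emph{Case $3$: $m\geq n$.} Consider the products
$$(y+a,\,M/2a)_p\ (y-b,\,M)_p\ (-1,\,2a)_p.$$
All three factors are trivial at the places in (a) and (c). In (d) the first is trivial and the other two are equal. At $p=2$ the product is $(-1,-2)_2=-1$.

Now let $p$ be odd with $\ord_pa=0$, so that the third factor is trivial. If $y\equiv-a\bmod p$, then $M\equiv2a$, and if $y\equiv b$, then $M\equiv1$. So the first two factors are trivial when $M$ is a unit. If $M$ is not a unit, the same congruences show that $y+a$ and $y-b$ are units. The product is then $((y+a)(y-b),M)_p$, which is trivial by (e). This again contradicts Hilbert reciprocity.
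\end{proof}

\end{document}
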